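\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\df}[1]{\emph{#1}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\frakX}{{\mathfrak X}}
\newcommand{\frakY}{{\mathfrak Y}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ft}{ft}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
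\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[The WDVV equations for smooth tropical varieties]{Virtual cycles and the WDVV equations for smooth tropical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\emph{2020 Mathematics Subject Classification:} Primary 14N35, 14T90, Secondary 05B35}
\keywords{Tropical geometry, Gromov-Witten theory, virtual classes, matroids}

\begin{document}

\begin{abstract}
The rational tropical curves in a tropical variety often form a polyhedral complex of the wrong dimension. We show that for every smooth tropical variety in $\RR^N$, realizable or not, this complex carries a balanced cycle of the expected dimension. These virtual cycles are uniquely determined by their behavior under glueing and pull-back and by a normalization. For projective varieties we prove that the resulting curve counts satisfy the WDVV equations, and that they agree with the genus 0 Gromov-Witten invariants of any algebraic variety with the given tropicalization.
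\end{abstract}

\maketitle

\section{Introduction}

The genus 0 Gromov-Witten invariants of a smooth projective variety count rational curves that meet given subvarieties. Their theory rests on two facts. The space of stable maps has a virtual fundamental class of the expected dimension, and this class splits on the locus of reducible curves. The splitting gives the WDVV equations, which for the plane amount to Kontsevich's formula \cite{KM}.

Gathmann and Markwig \cite{GM} proved this formula with tropical curves, and expressed the hope that their constructions would lead to a general tropical theory. For the target $\RR^N$, which corresponds to toric varieties, this has been achieved. The moduli space is a balanced fan of the expected dimension \cite{GKM}, WDVV equations are available \cite{Rau}, and tropical and algebraic counts agree \cite{Mik,NS,Ran1}. For other targets already the first step fails.

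\begin{example} \label{ex-cover}
Let $X \subset \RR^2$ be the tropical line with rays $e_1,e_2,e_3$, and consider double covers of $X$ whose five ends have directions $2e_1,e_2,e_2,e_3,e_3$. The corresponding complex covers move in a 1-parameter family. Tropically the two $e_2$-ends can merge at any distance from the origin, and so can the two $e_3$-ends. This gives a cone of dimension 2. There are also two rays of covers in which the end $2e_1$ splits before it reaches the origin, so that two copies of $X$ pass through that point.

The virtual cycle consists of these two rays and the two boundary rays of the cone. If $u_I$ denotes the tree with one edge of length 1 that separates the ends in $I$ from the others, their directions in the space of abstract curves are
\[ u_{24}+u_{35}, \qquad u_{25}+u_{34}, \qquad u_{23}, \qquad u_{45}. \]
The only relation among these vectors is that their sum is zero. So the four weights must be equal: the balancing condition determines the weight of a double cover from that of the line.
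\end{example}

In higher dimensions the excess is harder to control. A smooth tropical cubic surface can contain infinitely many lines \cite{Vig}, and a smooth tropical variety need not come from an algebraic one even locally.

Gathmann and Ochse \cite{GO} proposed to construct virtual cycles by glueing local pieces. Their framework, set up for curves and hypersurfaces, takes weights for the vertices as input and requires them to satisfy a balancing condition. They verified this for lines in surfaces (see also \cite{Gro}) and, with Markwig, for maps to curves \cite{GMO}. In both cases the weights come from algebraic geometry. Ranganathan and Usatine \cite{RU} attached balanced fans to an arbitrary matroid and identified them with virtual classes in the realizable case. They left open whether these lead to a Gromov-Witten theory for other matroids. Finally, the logarithmic degeneration formulas of \cite{ACGS,Ran2} express Gromov-Witten invariants as sums over tropical curves, but they start from an algebraic degeneration and their terms are again algebraic invariants.

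In this paper we treat all smooth tropical varieties $X \subset \RR^N$, i.e.\ all those that are locally Bergman fans of matroids. We prove the following.
\begin{enumerate}
\item There is exactly one way to assign virtual cycles to the spaces of rational curves in these varieties that is compatible with glueing and pull-backs and gives weight 1 to a point and to a line (theorem \ref{thm-main}).
\item If $X$ is projective, the resulting invariants satisfy the WDVV equations. They define an associative quantum product on tropical cycles modulo numerical equivalence (theorem \ref{thm-wdvv} and corollary \ref{cor-ring}).
\item If $X$ is the tropicalization of a projective variety, these invariants are its genus 0 Gromov-Witten invariants (theorem \ref{thm-corr}).
\end{enumerate}
No realizability is assumed in (a) and (b). Our incidence conditions are always cycles; we do not consider more general cohomology classes.

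For a single Bergman fan we follow the idea of \cite{RU} and take an Euler class built from the tautological quotient class of the matroid \cite{BEST}. This is only a class in K-theory, but torus localization shows that it behaves enough like a vector bundle for the Euler class to be supported on curves in the fan and to split along edges.

The main obstacle to a global construction is that a fan can be the Bergman fan of different matroids, or of one matroid in different ways, and there is no evident relation between the corresponding Euler classes. We overcome it by showing that the rigidity in example \ref{ex-cover} is a general phenomenon: all weights are forced by the balancing condition. The proof lowers the contact order of one end by a single step, in the spirit of Gathmann's recursion for relative invariants \cite{Gat}. For the WDVV equations we then follow the plan of \cite{GM} and show that a large cross-ratio forces a contracted edge. Their planar argument with strings is replaced by a dimension count that works for any $X$.

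Section \ref{sec-curves} describes the glueing of cycles and lists the conditions on virtual cycles. Section \ref{sec-euler} constructs the Euler classes, and section \ref{sec-unique} proves existence and uniqueness. The WDVV equations are derived in section \ref{sec-wdvv}, and the comparison with algebraic geometry is made in section \ref{sec-corr}.

\section{Smooth tropical varieties and their curves} \label{sec-curves}

We first fix our language and say what we require of a virtual cycle. Tropical cycles \cite{AR} have rational weights and may have components of several dimensions. The degree of a cycle is that of its 0-dimensional part. For a cycle or polyhedral set $Z$ and a point $w$, the \df{local cone} $Z_w$ is the fan that agrees with $Z-w$ near the origin.

\begin{definition}[Smooth tropical varieties]
Let $M$ be a matroid on a set $E$, and let $e_F$ denote the indicator vector of $F \subset E$. The \df{Bergman fan} $B(M) \subset \RR^E/\RR e_E$ consists of all $w$ whose level sets $\{w \ge c\} \subset E$ are flats. It is empty if $M$ has a loop. Otherwise it is a cycle of dimension $\rk M-1$ with all weights 1.

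A \df{chart} of a fan $X \subset \RR^N$ is a lattice isomorphism $\RR^N \cong \prod_j \RR^{E_j}/\RR e_{E_j}$ together with matroids $M_j$ such that $X = \prod_j B(M_j)$. We denote a chart by a single letter $M$. A \df{smooth fan} is a non-empty fan that has a chart. A \df{smooth tropical variety} is a pure-dimensional cycle $X \subset \RR^N$ with all weights 1 whose non-empty local cones are smooth fans.
\end{definition}

\begin{remark} \label{rem-matroid}
We recall some standard facts (see \cite{AK,FR}). We have $B(M)_w=B(M_w)$, where $M_w$ is the direct sum of the minors of $M$ between consecutive level sets of $w$. So a chart of $X$ induces charts of all $X_w$, including the empty ones. The lineality space $\Lambda$ of a non-empty fan $B(M)$ is spanned by the indicator vectors of the connected components of $M$, and these components form a chart of $B(M)/\Lambda$.

A product of Bergman fans is isomorphic to the Bergman fan of a parallel connection of the matroids. Removing parallel elements, we see that every smooth fan has a chart of the form $B(M) \times \{0\}$ with $M$ simple. Here $\{0\}$ is the Bergman fan of a matroid of rank 1.
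\end{remark}

\begin{remark}[Intersection theory] \label{rem-inter}
For a smooth fan $F$ let $Z^*(F)$ be the direct limit of the rational Chow rings of the toric varieties given by unimodular quasi-projective fan structures on $F$. This ring is generated by piecewise linear functions. By Poincar\'e duality (\cite{AHK} and \cite{ADH} theorem 1.6) the map $\alpha \mapsto \alpha \cdot F$ identifies it with the group of fan cycles in $F$. Linear maps of smooth fans induce pull-backs, and these are surjective for inclusions. In particular, a fan cycle supported on a smooth subfan $F' \subset F$ is divisible by $F'$ in $Z^*(F)$.

These operations commute with taking local cones. We therefore get a product $f^*\gamma \cdot Z$ whenever $\gamma$ is a cycle in a smooth tropical variety $X$ and $f$ is an affine map from the support of a cycle $Z$ to $X$. It satisfies the projection formula of \cite{AR}.

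If $F$ is the tropicalization of the complement of a hyperplane arrangement, the above Chow rings are also those of its closures in the toric varieties. The weight of a class on a cone is its degree on the corresponding stratum, and taking a local cone corresponds to restricting to a stratum.
\end{remark}

\begin{definition}[Curves]
A \df{degree} is a tuple $\Delta=(v_1,\dots,v_n)$ in $\ZZ^N$ with sum zero, where either $n \ge 3$, or $n=2$ and $v_1 \ne 0$. A \df{curve} of degree $\Delta$ is a balanced map $h:\Gamma \to \RR^N$ with integer direction vectors, defined on a metric tree with $n$ labeled unbounded ends, such that the end $x$ has direction $v_x$. All vertices have valence at least 3. Contracted ends are called \df{marked points}.

We denote the space of these curves by $\calM_\Delta$. For $n=2$ it is $\RR^N/\RR v_1$. For $n \ge 3$ it is the smooth fan $\calM_n \times \RR^N$, where $\calM_n$ is the space of abstract curves \cite{GKM,FR}. As the coordinate on the second factor we can use
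\begin{equation} \label{eq-coord}
h(s) - \dist(s,c) \cdot v_x,
\end{equation}
where $s$ is any point on the end $x$, and $c$ is the vertex at which the paths between $x$ and two other ends meet. Different choices of the three ends differ by linear functions on $\calM_n$. The position of the end $x$ is a linear map $\ev_x:\calM_\Delta \to \RR^N/\RR v_x$.
\end{definition}

\begin{definition}[Expected dimension]
The canonical divisor $K_X$ of a smooth tropical variety gives each cell of codimension 1 the number of adjacent maximal cells minus 2 as its weight. As in \cite{GO}, the \df{expected dimension} at a curve $h$ in $X$ with $n$ ends is
\[ \vdim h = n-3+\dim X-\deg h^*K_X. \]
\end{definition}

\begin{example} \label{ex-vdim}
Let $X=B(M) \times \{0\}$ with $M$ of rank $r$. The directions $v_x$ of the ends of a curve in $X$ lie in $X$. We represent them by vectors in $\ZZ^E$ with smallest entry 0. Then $\sum_x v_x = d \cdot e_E$ for an integer $d=d(\Delta) \ge 0$. Set
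\[ \rho(v) = \sum_{c \ge 1} \rk \{v \ge c\}. \]
This is the largest $v$-weight of a basis. For $u \ge v$ in $X$ with $u \ne v$ we have $\rho(u)>\rho(v)$, since the level sets are flats. The divisor on $X$ of the piecewise linear function $\rho(w) - \frac r{|E|}\sum_i w_i$ is $K_X$. So the expected dimension depends only on $\Delta$ and equals
\begin{equation} \label{eq-vdim}
\vdim \Delta = r(d+1)-4-\sum_x \big(\rho(v_x)-1\big).
\end{equation}
\end{example}

Next we describe a version of the glueing of \cite{GO}.

\begin{construction}[Glueing] \label{con-glue}
Let $h:\Gamma \to X$ be a curve of degree $\Delta$ in a smooth tropical variety. A \df{subdivision} of $h$ is a non-empty finite set $P \subset \Gamma$ that contains all vertices and no other points of contracted edges, and such that the local cone of $X$ is constant along each component $a$ of $\Gamma \setminus P$. We call these components \df{segments}.

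For $s \in P$ let $X_s=X_{h(s)}$, and let $\Delta_s$ be the tuple of outgoing directions at $s$. There is a linear map
\[ p_s : (\calM_\Delta)_h \to \calM_{\Delta_s} \]
that takes the part of a nearby curve close to $s$, extends its outer edges to infinity, and translates it by $-h(s)$. For a segment $a$ with direction $v_a$ and local cone $X_a$ we set
\[ \varepsilon_a = \ev_a^*(X_a/\RR v_a). \]
We regard this as a class on $\calM_{\Delta_s}$ for an endpoint $s$ of $a$, and by pull-back as a class on $(\calM_\Delta)_h$.

Now suppose that for each $s \in P$ we are given a fan cycle $Z_s$ in $\calM_{\Delta_s}$ supported on curves in $X_s$. For every segment $a$ at $s$ it is supported on the smooth fan $\varepsilon_a$. By remark \ref{rem-inter} we can thus write $Z_s = \varepsilon_a \cdot k_{s,a}$. Choose a root segment $a_0$, and let $a(s)$ be the segment at $s$ that leads to it. The \df{glueing} of the $Z_s$ is the fan cycle
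\begin{equation} \label{eq-glue}
\varepsilon_{a_0} \cdot \prod_{s \in P} p_s^* \, k_{s,a(s)} \;\in\; Z^*\big((\calM_\Delta)_h\big).
\end{equation}
Since $\varepsilon_a k_{s,a} = \varepsilon_b k_{s,b}$, we can move the root across any point of $P$ without changing the product. With the root next to $s$, the product involves $k_{s,a(s)}$ only through $Z_s$. Hence the glueing is independent of the root and of the chosen classes $k_{s,a}$, and it is linear in each $Z_s$. The formula also shows that it can be performed in stages.
\end{construction}

\begin{definition}[Virtual cycles] \label{def-virtual}
A \df{system of virtual cycles} assigns a cycle $V(X,\Delta)$ in $\calM_\Delta$ to every smooth tropical variety $X \subset \RR^N$ and every degree $\Delta$, for all $N$, such that the following conditions hold.
\begin{enumerate}
\item The cycle $V(X,\Delta)$ is supported on curves in $X$ and has dimension $\vdim h$ at a curve $h$. It is compatible with relabeling the ends, and it is a fan if $X$ is a fan.
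\item For every curve $h$ in $X$ and every subdivision, $V(X,\Delta)_h$ is the glueing of the cycles $V(X_s,\Delta_s)$.
\item The cycle $V(X,(\Delta,0))$ is the pull-back of $V(X,\Delta)$ under the forgetful map. If $q:\ZZ^{N'} \to \ZZ^N$ is surjective and $\Delta$ has at least 3 ends, then $V(q^{-1}X,\Delta)$ is the pull-back of $V(X,q\Delta)$.
\item Suppose that $X=\{0\}$ and $\Delta=(0,0,0)$, or that $X$ is a 1-dimensional smooth fan with at least 3 rays and $\Delta$ consists of their primitive generators. Then the only curve of degree $\Delta$ in $X$ has weight 1.
\end{enumerate}
\end{definition}

For $X=\RR^N$ conditions (c) and (d) give $V(X,\Delta)=\calM_\Delta$, which is the space used in \cite{GM,GKM}.

\section{Euler classes for matroid fans} \label{sec-euler}

In this section we construct cycles with these properties for a fan $X \subset \RR^N$ with a fixed chart $M$. We allow $X$ to be empty. Let $T=(\CC^*)^N$, and let $Y \supset T$ be the product of the permutohedral toric varieties of the ground sets in the chart. For $w \in \RR^N$ let $Y_w$ be the orbit closure of the smallest cone containing $w$. It is again a product of permutohedral varieties, and there is a toric projection $Y \to Y_w$.

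\begin{remark}[Tautological classes] \label{rem-taut}
Let $Q$ be the sum of the tautological quotient classes of the matroids in the chart. This is a torus-equivariant K-theory class on $Y$ with the following properties (\cite{BEST} sections 3, 5, and 7). We write $c_{\rm top}$ for the Chern class whose degree is the rank.
\begin{enumerate}
\item The Chern classes of $Q$ above its rank vanish, and $c_{\rm top}(Q)=X$ in $Z^*(\RR^N)$.
\item The restriction $Q|_{Y_w}$ is the sum of the classes of the minors that make up $M_w$. Its pull-back to $Y$ is the class of $M_w$.
\item If the matroids are realized over $\CC$, then $Q$ is the class of a globally generated equivariant vector bundle. This bundle has a section whose zero scheme is the closure of the realization in $Y$, and which is transversal to all orbits.
\end{enumerate}
\end{remark}

For a family $\pi:C \to S$ of nodal rational curves with a section $x$ in the smooth locus and a map $f:C \to Y$ we set
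\[ \calK_x = R\pi_*\big(f^*Q(-x)\big), \qquad \text{so that} \qquad R\pi_*f^*Q = x^*f^*Q + \calK_x. \]
For vector bundles this decomposition is familiar from \cite{Giv}. The rank of $\calK_x$ is the degree of $f^*Q$.

\begin{lemma} \label{lem-vanish}
On a space of genus 0 stable maps to $Y$ the classes $c_j(\calK_x)$ with $j>\rk \calK_x$ have degree 0 on all cycles.
\end{lemma}

\begin{proof}
Every cycle class has an equivariant lift. By the localization theorem (\cite{Kre} section 5.3) it therefore suffices to show that the equivariant class $c_j(\calK_x)$ vanishes on each fixed locus. The components of a fixed stable map are contracted to fixed points or cover invariant lines. The class $\calK_x$ is the sum, over the components $C'$, of the cohomology of $f^*Q(-x')$ on $C'$, where $x'$ is the special point that leads to $x$. The contracted parts of the curve contribute 0.

By remark \ref{rem-taut} (b) the restriction of $Q$ to an invariant line comes from matroids with at most two elements. These are realizable, so the restriction is the class of a globally generated equivariant bundle. Its pull-back to $C' \cong \PP^1$, twisted by $-x'$, has no $H^1$. Hence on the fixed locus $\calK_x$ has the rational Chern classes of an actual representation of a finite cover of the torus, and these vanish above the rank.
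\end{proof}

\begin{construction} \label{con-euler}
Let $U_\Delta$ be the coarse moduli space of maps $\PP^1 \setminus \{x_1,\dots,x_n\} \to T$ with vanishing orders $v_1,\dots,v_n$ at the punctures. For $n \ge 3$ it is $M_{0,n} \times T$, and its tropicalization is always $\calM_\Delta$.

We use the description of its degenerations in \cite{Ran1} (theorems A and B and section 3). If $\bar U_\Delta$ is the toroidal compactification given by a sufficiently fine fan structure on $\calM_\Delta$, then the map from $U_\Delta$ to the coarse space of stable maps to $Y$ extends to $\bar U_\Delta$. To describe it on the stratum of a curve $h$, let $P$ consist of the vertices of $h$ and the points where $h$ passes from one cone of $Y$ to another. The curve over a general point of the stratum has a component $C_s$ for each $s \in P$ and a node for each bounded segment. The map on $C_s$ is an element of $U_{\Delta_s}$, namely the initial form at $s$, followed by the projection to $Y_{h(s)}$. Taking initial forms at $s$ tropicalizes to the map $p_s$.

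Rational Chern classes descend to coarse spaces, so we can define
\[ k_x(M,\Delta) = c_{\rm top}(\calK_x) \quad \text{and} \quad V(M,\Delta) = c_{\rm top}(R\pi_*f^*Q) \qquad \text{in } Z^*(\calM_\Delta). \]
By lemma \ref{lem-vanish} and Poincar\'e duality the higher Chern classes of $\calK_x$ are zero in this ring. So $c_{\rm top}$ is multiplicative on sums of such classes and of pull-backs of $Q$. In particular, for every end $x$ we get
\begin{equation} \label{eq-factor}
V(M,\Delta) = \ev_x^*(X_{v_x}/\RR v_x) \cdot k_x(M,\Delta).
\end{equation}
\end{construction}

\begin{proposition} \label{prop-euler}
The cycles $V(M,\Delta)$ satisfy the conditions of definition \ref{def-virtual} if we use the induced charts in (b) and restrict the second part of (c) to the quotient by the lineality space.
\end{proposition}

\begin{proof}
The class $R\pi_*f^*Q$ is compatible with forgetting marked points. By remark \ref{rem-taut} (b) the class $Q$ is pulled back from the chart of the quotient by the lineality space. This gives (c), also for the classes $k_x$. In particular $k_x=1$ if all entries of $\Delta$ lie in the lineality space.

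Now let $h \in \calM_\Delta$ be arbitrary, and let $P$ be as in construction \ref{con-euler}. On the stratum of $h$ the class $\calK_x$ is the sum of the corresponding classes of the components $C_s$, each twisted at the point that leads to $x$. By remark \ref{rem-taut} (b) the summand for $s$ is pulled back from the chart $M_{h(s)}$ and the degree $\Delta_s$. Taking top Chern classes we obtain
\[ V(M,\Delta)_h = \varepsilon_{a_0} \cdot \prod_{s \in P} p_s^* \, k_{a(s)}(M_{h(s)},\Delta_s), \]
where $a_0$ is the last segment of the end $x$. By \eqref{eq-factor} we may move the root $a_0$ to any other segment.

If $h$ does not lie in $X$, then some segment has $\varepsilon_a=0$, and so $V(M,\Delta)_h=0$. If $h$ lies in $X$, the right side is the glueing \eqref{eq-glue}. A 2-valent point at which the local cone of $X$ does not change contributes the factor 1, so the formula holds for every subdivision. This proves (b) and the statement about the support. The dimension is the expected one since $\rk \calK_x = \deg f^*Q$ and $c_1(Q) \cdot X = K_X$ (\cite{BEST} theorem C).

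The first case of (d) is clear. In the second case the matroids have rank at most 2, so they are realizable. Then $\pi_*f^*Q$ is a vector bundle on the space of stable maps, with a section that cuts out the maps to the closure $\PP^1 \subset Y$ of the realization. A curve $h \ne 0$ of degree $\Delta$ does not lie in $X$, so the section has no zeros on the boundary of $\bar U_\Delta$. In $U_\Delta$ its zero scheme is the reduced point given by the inclusion of this $\PP^1$.
\end{proof}

We will need one explicit computation. It is the analogue of the fact that there is a line through two points.

\begin{lemma} \label{lem-line}
Let $M$ be a simple matroid of rank $r$ on a set $F$, let $G$ be a flat of rank $r-1$, and let $\Delta=(0,e_G,(e_i)_{i \notin G})$. Then $k_1(M,\Delta)$ has positive degree on the fibers of $\ev_1$.
\end{lemma}

\begin{proof}
For $r=1$ all directions are zero and $k_1=1$, so let $r \ge 2$. The degree is the same on all fibers. By \eqref{eq-factor} it is the weight of $\ev_{1*}V(M,\Delta)$ at a general point $w \in B(M)$. We take $w$ in the cone of a complete flag $\emptyset=G_0 \subset \dots \subset G_{r-1}=G$. All vectors in $\Delta$ are constant on $G$, so a curve in $B(M)$ through $w$ lies in
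\[ L = \{ u \in B(M) :\; u|_G = w|_G \}. \]

The level sets of a point $u \in L$ meet $G$ in the flats $G_j$, and each $G_j$ occurs. A level set that meets $G$ in $G_j$ has rank at most $j+1$, as otherwise the larger level sets would exceed rank $r$. So it is $G_j$ or the closure $\overline{G_j \cup i}$ for some $i \notin G$. It follows that $u$ is determined by an index $i \notin G$ with maximal $u_i$ together with this value, and all such data occur.

Thus $L$ is a tree with ends $e_G$ and $e_i$ for $i \notin G$. Each of its vertices lies on a cone of codimension 1, and the edges there correspond to the flats strictly between $G_{j-1}$ and $\overline{G_j \cup i}$ for some $i$ and $j$. Modulo the lineality space of the local cone of $B(M)$, their directions are the primitive generators of all rays of this local cone. A curve of degree $\Delta$ is embedded away from its marked point, so $L$ marked at $w$ is the only curve in question.

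We compute its weight by glueing, with the root at the marked point. By (c) and (d) the cycle at a vertex of $L$ consists of the translates of this vertex along the lineality space, with weight 1. Its factor in \eqref{eq-glue} therefore imposes that the vertex is not resolved and lies on this space. As the incoming edge is transversal to the space, the second condition just fixes the length of that edge. All intersections are thus transversal, and the glueing is a linear space of positive weight that maps bijectively onto $B(M)_w$.
\end{proof}

\section{Existence and uniqueness} \label{sec-unique}

The cycles of the last section were defined in terms of a chart. We will now show that the conditions of definition \ref{def-virtual} leave no freedom, so that in particular the chart does not matter.

\begin{proposition} \label{prop-unique}
Let $X$ be a smooth fan. Then $V(M,\Delta)$ is the same for all charts $M$ of $X$, and it equals $V(X,\Delta)$ for every system of virtual cycles.
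\end{proposition}

\begin{proof}
Consider two families of cycles for $X$, each coming from a chart or from a system of virtual cycles, and denote their difference by $W_\Delta$. We use induction on the dimension of $X$ modulo its lineality space. By (c) and (d) we may assume that the lineality space is zero and $X \ne \{0\}$. The proposition then holds for all local cones $X_w$ with $w \ne 0$.

Write $X=B(M) \times \{0\}$ with $M$ simple of rank $r \ge 2$. This chart need not be related to the two families. We use the notation of example \ref{ex-vdim} and a second induction on $d=d(\Delta)$. For $d=0$ the cycle $W_\Delta$ is supported on $\calM_n \times \{0\}$ by (b), and so it vanishes for dimensional reasons. Now let $d \ge 1$.

\smallskip
\emph{Step 1: the support of $W_\Delta$.}
Let $h$ be a curve of degree $\Delta$ in $X$, and let $s$ be a point of a subdivision. We call the components of $\Gamma \setminus \{s\}$ the branches at $s$. The direction in which a branch leaves $s$ is the sum of the vectors $v_x$ of its ends. Hence $d(\Delta_s) \le d$, with equality if and only if each of these sums has an entry 0. We call $s$ a \df{center} if $h(s)=0$ and $d(\Delta_s)=d$.

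If $o$ is a center, then for all $s \in \Gamma$ we have
\begin{equation} \label{eq-center}
h(s) = \sum_x \delta_x(s) \cdot v_x,
\end{equation}
where $\delta_x(s)$ is the length of the common part of the paths from $o$ to $s$ and to $x$. This vector has an entry 0. So a point $s \ne o$ maps to the origin only if all ends of its branch are contracted, and there is no second center.

Now apply (b) and both induction hypotheses. If $h$ has no center, then $(W_\Delta)_h=0$. If it has a center $o$, then $(W_\Delta)_h$ is the glueing of $W_{\Delta_o}$ with the common cycles of the two families at the other points. In particular, \emph{every curve in the support of $W_\Delta$ has a center $o$ with $W_{\Delta_o} \ne 0$.}

\smallskip
\emph{Step 2: an extremal degree.}
Assume that $W_\Delta \ne 0$ for some $\Delta$ with $d(\Delta)=d$. By (c) we need only consider degrees without contracted ends. Among all such degrees with $W_\Delta \ne 0$ and all pairs of distinct ends $x,y$, choose one for which $(\rho(v_x),\rho(v_y))$ is lexicographically maximal. Subject to this, let the number of ends be minimal.

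Recall that $\rho$ is strictly increasing. So for every curve in the support of $W_\Delta$, each of $x$ and $y$ is the only end on its branch at the center. By minimality the same is true for all other ends. Hence $W_\Delta$ is the origin with some weight $\omega \ne 0$, and $\vdim \Delta=0$.

Suppose that $\rho(v_y)=1$. Then all ends other than $x$ have $\rho=1$. Since $\rho(v_x) \le (r-1)d$, formula \eqref{eq-vdim} gives $0 \ge r+d-3$. This means $r=2$ and $d=1$, in which case $W_\Delta=0$ by (d). Therefore $\rho(v_y) \ge 2$.

\smallskip
\emph{Step 3: lowering the end $y$.}
Write $v=v_y$. Let $F$ be the flat on which $v$ is maximal, and let $G \subset F$ be a flat whose rank is smaller by one. Then $v'=v-e_{F \setminus G}$ lies in $X$, and $\rho(v')=\rho(v)-1>0$. Let $\Delta'$ be obtained from $\Delta$ by giving $y$ the direction $v'$ and adding an end of direction $e_i$ for each $i \in F \setminus G$. Call one of these new ends $z$. By \eqref{eq-vdim} the fan $W_{\Delta'}$ has dimension 1.

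For a curve in its support, $x$ is again the only end on its branch, by the maximality of $\rho(v_x)$. Let $\delta \ge 0$ be the length of the common part of the paths from the center to $y$ and to $z$. The linear coordinate \eqref{eq-coord} for the ends $x,y,z$ then has the value $-\delta \cdot v_x$. So the balancing condition for $W_{\Delta'}$ gives
\begin{equation} \label{eq-balance}
\sum_{\text{rays}} \text{weight} \cdot \delta(\text{primitive generator}) = 0.
\end{equation}

\smallskip
\emph{Step 4: the rays with $\delta>0$.}
Let $h$ be a curve on such a ray, with center $o$. The ends $y$ and $z$ lie on the same branch. Its direction is at least $v'+v_z$, and as its level sets are flats, it is at least $v$. By the maximality of $\rho(v_y)$ it equals $v$. So the ends on this branch other than $y$ have directions $e_H$ for flats $H$ that partition $F \setminus G$.

We can rescale each branch separately without changing the local cones $X_s$ and the degrees $\Delta_s$. The resulting curves have the same glueing, so they remain in the support of $W_{\Delta'}$. As this has dimension 1, no other branch contains a vertex.

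Let $\calM'$ be the local cone of the moduli space of the branch, with its first edge extended to an end. Up to a finite change of lattices we have
\[ (\calM_{\Delta'})_h = \calM_{\Delta_o} \times_{\RR^N/\RR v} \calM'. \]
The degree $\Delta_o$ has ends with directions $v_x$ and $v$. By maximality again, on the support of $W_{\Delta_o}$ the end with direction $v$ passes through the origin. Hence the glueing is a product
\[ (W_{\Delta'})_h = W_{\Delta_o} \times B. \]
Up to a positive factor, $B$ is the product of the classes $k_{s,a(s)}$ on the branch with the fiber of $\calM'$ over $0 \in \RR^N/\RR v$. It is invariant under rescaling the branch, so $\dim B \ge 1$. Therefore $\vdim \Delta_o=0$. But \eqref{eq-vdim} gives $\vdim \Delta_o=\sum_H(\rk H-1)$. So all flats $H$ are single elements, and $\Delta_o$ is $\Delta$ up to relabeling.

Next we claim that the branch has only one vertex. If some but not all of the ends $e_i$ had left the path from $o$ to $y$, then by \eqref{eq-center} the top level set of $h$ would lie strictly between $G$ and $F$. So they all leave at the same vertex. If two of them left along a common bounded edge, we could rescale that subtree separately without changing the order of the coordinates of $h$, which contradicts $\dim W_{\Delta'}=1$.

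The one vertex thus has local cone $X_v$ and degree $(-v,v',(e_i)_{i \in F \setminus G})$. By induction we may compute its cycle in the chart $M_v$. In the summand $M|F$ of $M_v$ this degree becomes $(0,e_G,(e_i))$, and in all other summands it becomes zero. So by lemma \ref{lem-line} the weight of the ray is a positive multiple of $\omega$.

Conversely, a curve of this shape exists in $X$, and the same computation applies to it. Hence the left side of \eqref{eq-balance} is a positive multiple of $\omega$. This contradicts $\omega \ne 0$.
\end{proof}

\begin{theorem}[Virtual cycles] \label{thm-main}
There is exactly one system of virtual cycles.
\end{theorem}

\begin{proof}
Uniqueness follows from proposition \ref{prop-unique} and condition (b). For a smooth fan we define $V(X,\Delta)=V(M,\Delta)$ with any chart. These cycles satisfy all conditions by proposition \ref{prop-euler}. For (c), note that $X$ and $q^{-1}X$ have the same quotient by their lineality spaces.

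Now let $X$ be arbitrary. To a curve $h$ in $X$ we assign the glueing $V_h$ of the cycles $V(X_s,\Delta_s)$. It is independent of the subdivision, since additional points contribute the factor 1. To all other curves we assign $V_h=0$. We have to show that for $h'$ near $h$ the local cone of $V_h$ at $h'-h$ is $V_{h'}$. This is clear if $h$ does not lie in $X$.

Otherwise consider the pieces $h'_s=p_s(h'-h)$. The curve $h'$ lies in $X$ if and only if every $h'_s$ lies in $X_s$. If one of them does not, both cycles are zero. If they all do, subdivisions of the $h'_s$ combine to a subdivision of $h'$ with the same local cones. Condition (b) for the fans $X_s$ then shows that both cycles are the glueing of the same pieces.

There are only finitely many combinatorial types of curves of degree $\Delta$ relative to a polyhedral structure on $X$, and $V_h$ depends only on the type. So the $V_h$ are the local cones of a cycle $V(X,\Delta)$. It satisfies (b) by construction. Conditions (a) and (c) can be checked on local cones, where they follow from those for the fans $X_s$.
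\end{proof}

\section{The WDVV equations} \label{sec-wdvv}

We now use the virtual cycles to count curves. From here on we write $\RR^N=\RR^{N+1}/\RR(1,\dots,1)$ with $N \ge 1$ and standard vectors $e_0,\dots,e_N$. The function $g_i(w)=w_i-\min_j w_j$ is large near the $i$-th coordinate hyperplane of tropical projective space.

\begin{definition}[Projective varieties]
A cycle in $\RR^N$ is \df{regular at infinity} if there is an $R>0$ such that, for every $i$, its local cones at all points with $g_i>R$ are invariant under translation by $\RR e_i$. By the balancing condition it is equivalent to require that all maximal cells meeting $\{g_i>R\}$ are parallel to $e_i$. A smooth tropical variety is \df{projective} if it is regular at infinity (cf.\ \cite{IKMZ}).
\end{definition}

For the rest of this section $X$ is smooth and projective. Sums and intersection products of cycles in $X$ that are regular at infinity have this property again.

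\begin{definition}[Tropical Gromov-Witten invariants]
Let $\Delta$ consist of $n$ marked points and $d$ copies of each of $e_0,\dots,e_N$, with at least 3 ends in total. We set $V_{d,n}=V(X,\Delta)/(d!)^{N+1}$, where the denominator accounts for the labeling of the non-contracted ends. For cycles $\gamma_j$ in $X$ that are regular at infinity we define
\[ \langle \gamma_1,\dots,\gamma_n \rangle_d = \deg \big( \ev_1^*\gamma_1 \cdots \ev_n^*\gamma_n \cdot V_{d,n} \big), \]
and for $n \ge 3$ the cycle
\[ m_d(\gamma_1,\dots,\gamma_{n-1}) = \ev_{n*} \big( \ev_1^*\gamma_1 \cdots \ev_{n-1}^*\gamma_{n-1} \cdot V_{d,n} \big). \]
\end{definition}

The next lemma says that curves which count cannot move off to infinity. It takes the place of the argument in \cite{GM} proposition 5.1. We denote the forgetful map to the abstract curve spanned by the marked points by $\ft:\calM_\Delta \to \calM_n$.

\begin{lemma} \label{lem-bounded}
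Let $n \ge 3$, and fix $i$ and $R>0$. Assume that the local cones of $X$ and of the cycles $\gamma_1,\dots,\gamma_n$ are invariant under $\RR e_i$ wherever $g_i>R$. Let $\alpha$ be any cycle in $\calM_n$. If $g_i \circ h>R$ somewhere on the subtree spanned by the marked points of a curve $h$, then $h$ has weight 0 in the 0-dimensional part of
\[ \ft^*\alpha \cdot \ev_1^*\gamma_1 \cdots \ev_n^*\gamma_n \cdot V_{d,n}. \]
\end{lemma}

\begin{proof}
We may assume that $h$ lies in $X$. Choose a subdivision $P$, and increase $R$ slightly so that it is not a value of $g_i \circ h$ on $P$ or at a break point of this function. Let $\Omega \subset \Gamma$ be a connected component of $\{g_i \circ h>R\}$ that meets the subtree of the marked points. Let $b$ be the number of its boundary points and $m$ the number of ends of direction $e_i$ in $\Omega$.

As $g_i$ is convex, the outgoing slopes of $g_i \circ h$ have a non-negative sum at every point. We add up these sums over $\Omega$. The outward slope is at most $-1$ at each boundary point. Far out it is 1 on the ends of direction $e_i$, and 0 on all other ends in $\Omega$. It follows that $m \ge b$.

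Let $\bar\Delta$ be the degree in $\RR^N/\RR e_i$ obtained by projecting $\Delta$ and forgetting these $m$ ends, which have become contracted. Cutting $\Gamma$ at the boundary of $\Omega$ leaves $b$ outer pieces, of some degrees $\Delta_1,\dots,\Delta_b$. Near $h$ we thus have an affine map
\[ \Phi: \calM_\Delta \to \calM_{\bar\Delta} \times \calM_{\Delta_1} \times \cdots \times \calM_{\Delta_b}. \]
The first factor has dimension $\dim \calM_\Delta-m-1$. The first component of $\Phi$ determines each of the others up to a translation in the direction $e_i$. So the image of $\Phi$ has dimension at most
\[ \dim \calM_\Delta-m-1+b < \dim \calM_\Delta. \]

By the projection formula it now suffices to show that the local cone of our cycle at $h$ is a pull-back along $\Phi$. We use \eqref{eq-glue} with the root at the first marked point. The class $\ft^*\alpha$ comes from $\calM_{\bar\Delta}$. All factors that belong to points of $P$ or marked points outside $\Omega$ come from the spaces $\calM_{\Delta_j}$. For a marked point in $\Omega$ the local cones of $X$ and $\gamma_j$ are pulled back from $\RR^N/\RR e_i$.

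Finally, let $s \in P \cap \Omega$. If all directions at $s$ are multiples of $e_i$, we can take $k_{s,a(s)}=1$. Otherwise, by definition \ref{def-virtual} (c), the cycle $V(X_s,\Delta_s)$ is pulled back from the space in which we divide by $e_i$ and omit the edges that lead only to forgotten ends. So we can choose $k_{s,a(s)}$ to come from $\calM_{\bar\Delta}$ as well.
\end{proof}

\begin{proposition} \label{prop-regular}
The cycles $m_d(\gamma_1,\dots,\gamma_{n-1})$ are regular at infinity.
\end{proposition}

\begin{proof}
Choose $R$ large enough for $X$ and all $\gamma_j$. Assume that the $k$-dimensional part of the cycle has a maximal cell $\sigma$ that meets $\{g_i>R\}$ and is not parallel to $e_i$. Through a general point $w \in \sigma$ with $g_i(w)>R$ we can find $k$ hyperplanes with rational slopes that are parallel to $e_i$ and together cut $\sigma$ transversally. Let $\gamma_n$ be their intersection product with $X$. Then $\gamma_n \cdot m_d(\gamma_1,\dots,\gamma_{n-1})$ has non-zero weight at $w$. By the projection formula this contradicts lemma \ref{lem-bounded}.
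\end{proof}

\begin{theorem}[WDVV equations] \label{thm-wdvv}
Let $X$ be a smooth projective tropical variety, and let $\gamma_1,\dots,\gamma_n$ with $n \ge 4$ be cycles in $X$ that are regular at infinity. Then for every $d \ge 0$ the number
\[ \sum_{d_1+d_2=d} \;\; \sum_{I \sqcup J=\{5,\dots,n\}} \deg \big( m_{d_1}(\gamma_1,\gamma_2,\gamma_I) \cdot m_{d_2}(\gamma_3,\gamma_4,\gamma_J) \big) \]
is symmetric in $\gamma_1,\dots,\gamma_4$. Here $\gamma_I$ stands for the cycles $\gamma_j$ with $j \in I$.
\end{theorem}

\begin{proof}
Let $Z$ be the 1-dimensional part of $\ev_1^*\gamma_1 \cdots \ev_n^*\gamma_n \cdot V_{d,n}$, and let $\ft_4$ be the forgetful map to $\calM_4$ given by the first four marked points. The cycle $\ft_{4*}Z$ is a multiple of $\calM_4$. So the degree of $\ft_4^*(t) \cdot Z$ is the same for all points $t$ on the three open rays. We will show that it equals the sum in the theorem if $t$ lies far out on the ray that separates $1,2$ from $3,4$.

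Let $h$ be a curve in the support of $\ft_4^*(t) \cdot Z$. By lemma \ref{lem-bounded} the subtree of its marked points maps to the compact set where all $g_i \le R$, and $R$ does not depend on $t$. The non-contracted edges of this subtree have non-zero integer directions, so their lengths are bounded. For large $t$ there must therefore be a contracted edge that separates $1,2$ from $3,4$.

By the balancing condition the two sides of this edge have $d_1$ and $d_2$ ends in each of the directions $e_i$, for some $d_1+d_2=d$. Fix the distribution of all ends, and let $\Delta_1,\Delta_2$ be the degrees of the two sides, each with the cut edge as an additional marked point. The curves with such an edge form an open subset
\[ (\calM_{\Delta_1} \times_{\RR^N} \calM_{\Delta_2}) \times \RR_{>0} \]
of $\calM_\Delta$. We apply \eqref{eq-glue} with the contracted edge as the root. It shows that on this subset $V(X,\Delta)$ is the product of $\RR_{>0}$ with the intersection of the pull-backs of $V(X,\Delta_1)$ and $V(X,\Delta_2)$. This intersection is taken in the smooth variety $\calM_{n_1} \times \calM_{n_2} \times X$, where $n_j$ is the number of ends of $\Delta_j$.

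So on this subset $Z=Z_0 \times \RR_{>0}$ for a 0-cycle $Z_0$. The curves in $Z_0$ have no contracted bounded edge, since by the same argument $Z_0$ would be invariant under changing its length. Hence no curve is counted for two distributions of the ends. The map $\ft_4$ has slope 1 along $\RR_{>0}$, so for large $t$ this subset contributes $\deg Z_0$. Pushing forward to $X$ and using the projection formula we find
\[ \deg Z_0 = \binom d{d_1}^{-(N+1)} \deg \big( m_{d_1}(\gamma_1,\gamma_2,\gamma_I) \cdot m_{d_2}(\gamma_3,\gamma_4,\gamma_J) \big). \]
There are $\binom d{d_1}^{N+1}$ ways to distribute the non-contracted ends, and the theorem follows.
\end{proof}

Let $N^*(X)$ be the ring of cycles in $X$ that are regular at infinity, modulo those whose product with every such cycle has degree 0.

\begin{corollary}[Quantum product] \label{cor-ring}
The formula $\alpha * \beta=\sum_{d \ge 0} m_d(\alpha,\beta) \, q^d$ defines a commutative and associative product with unit $X$ on $N^*(X)[[q]]$. For $q=0$ it is the intersection product.
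\end{corollary}

\begin{proof}
The cycle $m_d(\alpha,\beta)$ is regular at infinity by proposition \ref{prop-regular}. The number $\deg(m_d(\alpha,\beta) \cdot \gamma)=\langle \alpha,\beta,\gamma \rangle_d$ is symmetric in its three arguments. So the product is well defined on $N^*(X)[[q]]$ and commutative, and
\[ \deg \big( ((\alpha*\beta)*\gamma) \cdot \delta \big) = \deg \big( (\alpha*\beta) \cdot (\gamma*\delta) \big). \]
The right side is symmetric by theorem \ref{thm-wdvv}, which gives associativity. As $V_{0,3}=X$, we have $m_0(\alpha,\beta)=\alpha \cdot \beta$. For $d>0$ we have $\langle X,\beta,\gamma \rangle_d=0$, because the cycle in question is pulled back under the map that forgets the first marked point.
\end{proof}

For $X=\RR^2$, two lines, and $3d-2$ points, theorem \ref{thm-wdvv} is the relation from which Kontsevich's formula is derived in \cite{GM}.

\section{The correspondence theorem} \label{sec-corr}

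It remains to compare our numbers with the algebraic ones. We work over the field of complex Puiseux series, and for a subvariety $Z \subset \PP^N$ we write $\trop Z$ for the tropicalization of $Z \cap T$ with its multiplicities.

\begin{remark}
If $Z$ meets all coordinate subspaces properly, then $\trop Z$ is regular at infinity. Indeed, suppose that $g_i$ is unbounded on a maximal cell $\sigma$. Then the recession cone of $\sigma$ meets the relative interior of a cone $\tau \ni e_i$ of the fan of $\PP^N$. The projection of $\sigma$ along $\tau$ lies in the tropicalization of the intersection of $Z$ with the orbit of $\tau$ (\cite{MS} section 6.2). This has dimension $\dim Z-\dim \tau$, so $\sigma$ is parallel to $\tau$.
\end{remark}

Let $\calX \subset \PP^N$ be a smooth variety that is transversal to all coordinate subspaces, and assume that $X=\trop \calX$ is a smooth tropical variety. Let $Z_1,\dots,Z_n \subset \calX$ be subvarieties that meet all coordinate subspaces properly. By the moving lemma such subvarieties generate the Chow groups of $\calX$.

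\begin{construction} \label{con-model}
Choose a regular rational polyhedral subdivision $\calP$ of $\RR^N$ with the following properties. Its recession fan refines the fan of $\PP^N$, and $X$ and all $\trop Z_j$ are unions of cells. At each $w \in X$ its local fan refines the permutohedral fan of a chart of $X_w$ modulo its lineality space. This can be arranged by cutting with finitely many hyperplanes. After a base change and a further subdivision, $\calP$ defines a regular toric scheme $\frakY$ over $\CC[[t]]$ with reduced special fiber (\cite{HK} section 2). We write $\frakY_\tau$ for the closed stratum of a cell $\tau$, and $\frakX$ for the closure of $\calX \cap T$.

A variety whose tropicalization is a Bergman fan with weights 1 is a linear space \cite{KP}. Consequently all initial degenerations of $\calX \cap T$ are complements of hyperplane arrangements, and the multiplication map $T \times \frakX \to \frakY$ is smooth (see \cite{KS}, and \cite{HK} section 3). We note three consequences.
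\begin{enumerate}
\item The scheme $\frakX$ is regular and transversal to all strata, and its normal bundle is globally generated. Its generic fiber is the preimage of $\calX$.
\item If $\tau \not\subset X$, then $\frakX$ does not meet $\frakY_\tau$. If $\tau \subset X$, then $\frakY_\tau$ maps to the permutohedral variety of the chosen chart, and $\frakX \cap \frakY_\tau$ is the transversal zero scheme of the pull-back of the section in remark \ref{rem-taut} (c).
\item The closure of $Z_j \cap T$ defines a rational Chow cohomology class $\zeta_j$ on the regular scheme $\frakX$, which restricts to the pull-back of $[Z_j]$ on the generic fiber. Its degrees on the strata are the multiplicities of $\trop Z_j$ (cf.\ \cite{MS} section 6.7). So by remark \ref{rem-inter} its restriction to $\frakX \cap \frakY_\tau$ is the class of the local cone of $\trop Z_j$ along $\tau$, and it extends to $\frakY_\tau$.
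\end{enumerate}
\end{construction}

\begin{theorem}[Correspondence theorem] \label{thm-corr}
In this situation we have
\[ \int_{[\bar M_{0,n}(\calX,d)]^{\rm vir}} \ev_1^*[Z_1] \cdots \ev_n^*[Z_n] \;=\; \langle \trop Z_1,\dots,\trop Z_n \rangle_d \]
whenever $n+d(N+1) \ge 3$. Here $\bar M_{0,n}(\calX,d)$ is the space of stable maps whose degree in $\PP^N$ is $d$.
\end{theorem}

\begin{proof}
Let $f:C \to \frakY$ be a family of nodal rational curves over a base $S$. We give the locus $\iota:S_\frakX \to S$ of curves that map to $\frakX$ its derived structure as the Weil restriction of $f^{-1}(\frakX)$. By (a) above the pull-back of the normal bundle has no $R^1\pi_*$, so $\iota$ is a quasi-smooth closed immersion. It therefore has a virtual pull-back $\iota^!$ \cite{Man,Kha}. Such pull-backs commute with base change, composition, proper push-forward, and specialization. For the derived zero locus of a section of a vector bundle they give the Euler class.

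For a proper $n$-marked family over a field we set
\[ \varphi(S) = \deg \big( \ev_1^*\zeta_1 \cdots \ev_n^*\zeta_n \cap \iota^![S] \big). \]
If $S$ only maps to the coarse space of stable maps, we pass to a finite cover and divide by its degree.

Let $\Delta$ be the degree used to define $V_{d,n}$. The map from $U_\Delta$ to the smooth irreducible stack $\bar M_{0,n}(\PP^N,d)$ has degree $(d!)^{N+1}$, since it forgets the labeling of the intersections with the coordinate hyperplanes. The virtual pull-back of the fundamental class of this stack is the virtual class of $\bar M_{0,n}(\calX,d)$ \cite{Man}. So on a compactification of $U_\Delta$ over the generic point, $\varphi$ is $(d!)^{N+1}$ times the left side of the theorem.

To specialize this number we apply the description in construction \ref{con-euler} to a projective completion of the toric variety of the cone over $\calP$. A sufficiently fine polyhedral subdivision of $\calM_\Delta$ then gives a proper flat model of $U_\Delta$ that maps to the coarse space of stable maps to $\frakY$. After a base change its special fiber is reduced. It has one component $\bar U_h$ for each vertex $h$ of the subdivision, and this is a toroidal compactification with fan $(\calM_\Delta)_h$. It therefore suffices to show that $\varphi(\bar U_h)$ is the weight of $h$ in the 0-dimensional part of
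\[ \ev_1^*(\trop Z_1) \cdots \ev_n^*(\trop Z_n) \cdot V(X,\Delta). \]

If $h$ does not lie in $X$, then every curve over $\bar U_h$ meets a stratum that is disjoint from $\frakX$, and both numbers are zero.

Otherwise let $P$ consist of the vertices of $h$ and the points where it passes from one cell of $\calP$ to another. The family is a union of subfamilies $C_s$ for $s \in P$, where $C_s$ maps to the stratum $\frakY_\tau$ of the cell containing $h(s)$. On this stratum $\frakX$ is cut out by a section of a bundle $Q_s$, by (b) above. Choose an end $x$ as the root. We impose the condition of lying in $\frakX$ first on the point $x$, and then on the curves $C_s$ in the order of their distance from $x$.

The first condition is the vanishing of a section of a bundle with Euler class $\varepsilon_{a_0}$. When we reach $C_s$, the section of $f^*Q_s$ is already required to vanish at the point $x_s$ that leads to $x$. So the new condition is the derived zero locus of a section of the vector bundle $\pi_*(f^*Q_s(-x_s))$ of this subfamily. This bundle is defined on all of $\bar U_h$, and its Euler class is $p_s^*k_{s,a(s)}$.

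Hence $\iota_*\iota^![\bar U_h]$ is the glueing \eqref{eq-glue}, which is $V(X,\Delta)_h$. By (c) above the classes $\ev_j^*\zeta_j$ are the restrictions of classes on $\bar U_h$ that represent the local cones of $\ev_j^*(\trop Z_j)$. So $\varphi(\bar U_h)$ is the required weight.
\end{proof}

\end{document}
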